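\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}

\begin{document}

\title{On the largest family of hypersurfaces with rational maps
to varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the locus of smooth hypersurfaces of degree $d$ in $\bP^{n+1}$,
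$n\geq 2$, which have a dominant rational map of degree $>1$ to a variety of
general type. For large $d$ we compute its dimension exactly, and we prove that
its only component of maximal dimension consists of the hypersurfaces whose
equation is invariant under a reflection. For surfaces in $\bP^3$ the same
holds for maps to arbitrary non-rational surfaces.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth complex projective variety of general type. The subfields
of finite index in $\bC(X)$ which are function fields of varieties of general
type form the Iitaka--Severi set of $X$. This set is finite
(see \cite{HM}), and its cardinality is denoted by $s(X)$. Thus $s(X)=1$ means
that $X$ has no dominant rational map of finite degree $>1$ to a variety of
general type.

Guerra and Pirola \cite{GP} proved that $s(X)=1$ for a general surface
$X\subset\bP^3$ of degree $5\leq d\leq 11$. They conjectured the same for a
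very general hypersurface of general type in any dimension, and more strongly
that the target of any map of degree $>1$ is rationally connected. Lee and
Pirola \cite{LP} settled the case of surfaces: if $X\subset \bP^3$ is very
general of degree $d\geq5$, the target is always rational. For morphisms in
higher dimension see Amerik \cite{Am} and Lee, Luo and Zhang \cite{LLZ}.

Statements about the very general hypersurface say that the exceptions have
positive codimension. Here we ask what this codimension is, and which is the
largest family of exceptions. The model is the theorem of Green \cite{Gr} and
Voisin \cite{Vo} on the largest component of the Noether--Lefschetz locus. We
answer both questions in every dimension, for large degree.

Fix $n\geq2$ and write $\bP=\bP^{n+1}$. Let
$$N(d)=\binom{d+n+1}{n+1}$$
be the dimension of the space of forms of degree $d$ on $\bP$, and let
$U_d\subset\bP^{N(d)-1}$ be the space of smooth hypersurfaces of degree
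$d\geq n+3$. Call a smooth projective $n$-fold $Y$ {\em admissible} if it is of
general type, or if $n=2$ and $Y$ is not rational. Let
$\Sigma(d,m)\subset U_d$ be the set of hypersurfaces having a dominant rational
map of degree $m$ to an admissible variety, and put
$$\Sigma(d)=\bigcup_{m\geq2}\Sigma(d,m).$$
These sets are countable unions of locally closed subvarieties, and by their
dimension we mean the largest dimension of these subvarieties. Finally let
$\cR(d)\subset U_d$ be the set of hypersurfaces which in suitable coordinates
have an equation $F(x_0^2,x_1,\dots,x_{n+1})=0$. For $d\geq n+4$ they all have
$s(X)>1$. Our main result is the following (see \ref{main}).
\medskip

\noindent{\bf Theorem.}
{\em For every $n\geq2$ there is $d_0(n)$ such that for $d\geq d_0(n)$
$$\operatorname{codim}_{U_d}\Sigma(d)=
\sum_{\substack{1\leq i\leq d\\ i\ {\rm odd}}}\binom{d-i+n}{n}-2(n+1).$$
This is the codimension of the irreducible locus $\cR(d)$, and
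$\Sigma(d)\setminus\cR(d)$ has strictly smaller dimension.}
\medskip

The codimension is asymptotic to $N(d)/2$. So $s(X)=1$ holds for the very
general member of {\em any} family which has a little more than half of the
moduli. For surfaces of large degree, the conclusions of \cite{GP} and
\cite{LP} hold for the very general member of any irreducible family of
codimension less than
$$\left\lfloor\frac{(d+1)(d+3)(2d+1)}{24}\right\rfloor-6,$$
and this number cannot be increased. By comparison, the Noether--Lefschetz
theorem, on which \cite{GP} relies, already fails in codimension $d-3$.

The theorem follows from an estimate which is uniform in the degree of the map
(see \ref{uniform}). Put
$$\kappa_n=(3/5)^{n+1}+(2/5)^{n+1}\leq 7/25.$$

\noindent{\bf Theorem.}
{\em Let $\varepsilon>0$. If $d$ is large in terms of $n$ and $\varepsilon$,
then for all $m\geq2$}
$$\dim\Sigma(d,m)\leq\big(\max\{1/m,\kappa_n\}+\varepsilon\big)N(d).$$

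The proof treats large and bounded $m$ separately. For large $m$ we follow the
plan of the moduli count in \cite{GP} and \cite{LP}: we bound the moduli of the
targets, and then the moduli of maps to a fixed target. For the second step we
use the normal bundle of the graph in $\bP\times Y$, in place of the
ramification divisor. If this bundle is not too unstable, its sections are
controlled by the Clifford inequality of Feyzbakhsh and Li \cite{FL} for plane
curves. Otherwise we find a large subfamily which moves along the destabilizing
line bundle. This subfamily sweeps out a cover of $\bP$, and the Hodge index
theorem bounds its dimension (\ref{fixed}).

For bounded $m$ we show that the components of $X\times_YX$ extend to
correspondences of bounded degree on $\bP$ (\ref{extend}). This is in the
spirit of Halphen's theorem that space curves of large genus lie on surfaces of
small degree. Outside a small locus, the equation of $X$ is then an eigenvector
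for these correspondences, and this gives the factor $1/m$ (\ref{bounded}).
Self-correspondences of the very general hypersurface were studied by
Lazarsfeld and Martin \cite{LM}.

We do not prove the full conjecture of \cite{GP}. The bound $d_0(n)$ is not
computed, and for $n\geq3$ our estimate for the moduli of the targets requires
them to be of general type.

Throughout, $H$ is the hyperplane class. The constants in the symbol $O(d^n)$
depend only on $n$, and those in $O_m(d^n)$ only on $n$ and $m$.

\section{Target varieties}

This section contains the two facts about the targets which will be needed: a
vanishing for the pullback of the tangent bundle, and a bound for the number of
moduli.

\subsection{Vanishing}

Let $X\in U_d$ and let $f:X\dashrightarrow Y$ be dominant, with $Y$ admissible.
Since $X$ is simply connected we have $q(Y)=0$, and so $\kappa(Y)\geq0$. If $Y$
is a surface not of general type, we always take it minimal. The map $f$ is
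defined outside a subset of codimension two. For a vector bundle $E$ on $Y$ we
write $f^*E$ for the reflexive extension of the pullback to $X$.

If $n=2$ and $\kappa(Y)=1$, there is an elliptic fibration $\pi:Y\to\bP^1$,
with multiple fibers of multiplicities $\nu_i$ over points $p_i$. The canonical
bundle formula (\cite{BHPV}, V.12) gives a canonical divisor
$\pi^*\Lambda_Y$, where $\Lambda_Y$ is a $\bQ$-divisor on $\bP^1$ of degree
\begin{equation}\label{lambda}
\lambda=\chi(\cO_Y)-2+\sum(1-1/\nu_i)>0.
\end{equation}

\begin{lemma}\label{vanishing}
Put $L=f^*K_Y$. Then $L\cdot H^{n-1}\geq0$ and $H^0(X,f^*T_Y)=0$.
\end{lemma}

\begin{proof}
The inequality holds since $\kappa(Y)\geq0$. From
$T_Y=\Omega_Y^{n-1}\otimes K_Y^{-1}$ we get an inclusion
$f^*T_Y\subset\Omega_X^{n-1}\otimes L^{-1}$, and we show that the latter sheaf
has no sections. If $Y$ is of general type then $L$ is big, while by
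Bogomolov's theorem \cite{Bo} a line bundle contained in $\Omega^{n-1}_X$ has
Iitaka dimension at most $n-1$. If $n=2$ and $\kappa(Y)=0$ then $L$ is torsion,
hence trivial, and $H^0(\Omega^1_X)=0$.

Let $n=2$ and $\kappa(Y)=1$. Take a blow up $W\to X$ which resolves $f$. Since
$q(W)=0$, the Stein factorization of $W\to Y\to\bP^1$ is a fibration
$\rho:W\to\bP^1$. Let $\Lambda$ be the pullback of $\Lambda_Y$ to the base of
$\rho$. Then $\deg\Lambda>0$, the divisor $\rho^*\Lambda$ is integral, and its
image in $X$ represents $L$. A non-zero section of $\Omega^1_X\otimes L^{-1}$
is a rational $1$-form $\alpha$ whose order along each curve of $X$ is at least
the coefficient of that curve in $\rho^*\Lambda$.

Let $j$ be large and divisible, and let $g\neq0$ be a rational function on
$\bP^1$ with $\operatorname{div}g+j\Lambda\geq0$. Then $g^{1/j}\alpha$ is a
holomorphic form on a resolution of a finite cover of $X$. So it is closed,
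that is $j\,d\alpha=-d\log g\wedge\alpha$. Two choices of $g$ with non-constant
ratio show that $\alpha$ vanishes on the general fiber of $\rho$, and then that
$d\alpha=0$. Hence $\alpha=\rho^*\alpha_0$ for a rational form $\alpha_0$ on
$\bP^1$.

The fiber over any point $p$ has a component which is not contracted in $X$.
If $e$ is its multiplicity and $\Lambda_p$ is the coefficient of $p$ in
$\Lambda$, then
$$e(\operatorname{ord}_p\alpha_0+1)-1\geq e\Lambda_p,$$
so $\operatorname{ord}_p\alpha_0\geq\lfloor\Lambda_p\rfloor$. It follows that
$\deg\lfloor\Lambda\rfloor\leq-2$, and therefore at least three of the
$\Lambda_p$ are not integers. Since $\rho^*\Lambda$ is integral, $\rho$ has at
least three multiple fibers. Then $\pi_1(W)$ surjects onto the orbifold
fundamental group of a sphere with at least three cone points. This group is
non-trivial, a contradiction.
\end{proof}

\subsection{Moduli estimate}

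\begin{definition}\em
A {\em family of maps of degree $m$} consists of a smooth irreducible variety
$B$ with a quasi-finite morphism $B\to U_d$, a smooth projective family
$\cY\to B$ of $n$-folds, and a rational map $\cX\dashrightarrow\cY$ over $B$
which induces dominant maps $f_b:X_b\dashrightarrow Y_b$ of degree $m$. Here
$\cX\subset\bP\times B$ is the pullback of the universal hypersurface. The
family has {\em fixed target} $Y$ if $\cY=Y\times B$.
\end{definition}

Since Hilbert schemes have countably many components, $\Sigma(d,m)$ is a
countable union of images of families with admissible targets. We may replace
$B$ by a dense open subset of a generically finite cover. So any construction
on the geometric generic fiber may be assumed to extend over $B$.

\begin{proposition}\label{moduli}
There is a constant $c=c(n)$ with the following property. Given a family of
maps of degree $m$ over $B$ with admissible targets, there is a family with
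fixed admissible target over a base $B'$, such that
$$\dim B'\geq\dim B-c\,(d^{n+1}/m+d^2).$$
\end{proposition}

\begin{proof}
(a) Assume that the targets are of general type. By \cite{HM,Ta,Ts} there is
$r=r(n)$ such that $|jK_Y|$ is birational for all $j\geq r$ and all smooth
projective $n$-folds $Y$ of general type. After a general projection and a blow
up, we have a family of morphisms $g_b:Y_b\to\bP^{n+1}$, birational onto
hypersurfaces $Y'_b$, such that $rK_{Y_b}-A_b$ is effective, where
$A_b=g_b^*\cO(1)$. We bound the rank of the map $b\mapsto Y'_b$ at a general
point, omitting the index $b$.

A tangent vector to $B$ defines a section of the normal sheaf
$g^*T_{\bP^{n+1}}/T_Y$. The determinant maps this sheaf to
$\cO_Y(K_Y+(n+2)A)$, isomorphically at the general point. If the resulting
section of this line bundle is zero, the derivative of the equation of $Y'$
vanishes on $Y'$, and so it is a multiple of that equation. The rank is
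therefore at most
$$h^0(K_Y+(n+2)A)\leq h^0(jK_Y),\qquad j=(n+2)r+1.$$
The $j$-canonical image of $Y$ has degree at least $h^0(jK_Y)-n$, and $X$ maps
onto it with degree $m$ by a subsystem of $|jK_X|$. Hence
$$m\,(h^0(jK_Y)-n)\leq j^nK_X^n\leq j^nd^{n+1}.$$
We take for $B'$ an open subset of a component of a general fiber of
$b\mapsto Y'_b$.
\smallskip

(b) Assume that the targets are minimal surfaces with $\kappa=0$ or $1$, and
let $Y$ be one of them. By Kuranishi's theorem the set of $b$ with $Y_b\cong Y$
contains an analytic germ of codimension at most $h^1(T_Y)$. This set is the
image of the scheme $\operatorname{Isom}_B(\cY,Y\times B)$, which has countably
many components. A suitable subvariety $B'$ of one of them carries a family
with fixed target and has $\dim B'\geq\dim B-h^1(T_Y)$. It remains to bound
$h^1(T_Y)$.

If $\kappa(Y)=0$ then $Y$ is a K3 or an Enriques surface and $h^1(T_Y)\leq20$.
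Let $\kappa(Y)=1$. We have $h^0(T_Y)=0$ by \ref{vanishing}, so Riemann--Roch
gives
$$h^1(T_Y)=10\chi(\cO_Y)+h^0(\Omega^1_Y(K_Y)),$$
and $\chi(\cO_Y)\leq\lambda+2$ by (\ref{lambda}). Let $F$ be the class of a
fiber. The saturation of $\pi^*\Omega^1_{\bP^1}$ in $\Omega^1_Y$ is
$M=-2F+\sum_p(F_p-(F_p)_{\rm red})$, and the quotient is contained in
$\cO_Y(K_Y+2F)$. Every non-multiple fiber has a component of multiplicity one,
and all components of the fiber over $p_i$ have multiplicity $\nu_i$. Therefore
the line bundle $\pi_*\cO_Y(K_Y+M)$ has degree at most
$\lambda-2+\sum(1-1/\nu_i)\leq2\lambda$. We obtain
$$h^0(\Omega^1_Y(K_Y))\leq h^0(K_Y+M)+h^0(2K_Y+2F)
\leq(2\lambda+1)+(2\lambda+3).$$
Finally $\lambda\leq f^*K_Y\cdot H\leq K_X\cdot H\leq d^2$. Thus
$h^1(T_Y)\leq14d^2+24$.
\end{proof}

\section{Hypersurfaces of projective space}

In this section $X\in U_d$ is an arbitrary smooth hypersurface. We bound the
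sections of a sheaf on $X$ in terms of its slopes, and we apply the bound to
covers of $\bP$ and to correspondences on $X$.

\subsection{Stability and sections}

We normalize the slope of a torsion free sheaf $E$ on $X$ by
$$\mu(E)=\frac{c_1(E)\cdot H^{n-1}}{d\cdot\operatorname{rk}E},$$
so that $\mu(\cO_X(1))=1$, and similarly on a smooth plane curve of degree $d$.
The {\em slopes of $E$} are those of its Harder--Narasimhan factors, each
repeated as many times as the rank of the factor. The largest is
$\mu_{\max}(E)$. We use the following part of \cite{FL}, Theorem 5.5.

\begin{theorem}[Feyzbakhsh--Li]\label{clifford}
Let $E$ be a semistable bundle of rank $r$ and degree $ard$ on a smooth plane
curve of degree $d\geq5$. If $1\leq a\leq(d-3)/2$ then
$$h^0(E)\leq r(a+1)(a+2)/2.$$
\end{theorem}

By Serre duality and Riemann--Roch the same inequality holds for
$1\leq a\leq d-4$.

\begin{lemma}\label{sections}
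Let $E$ be a torsion free sheaf of rank $r$ on $X$, and let $a\geq0$ be an
integer with $\mu_{\max}(E)\leq a$ and $a+r\leq d-5$. Then
$h^0(E)\leq r\,N(a+r+1)$.
\end{lemma}

\begin{proof}
First let $G$ be a bundle of rank $r$ on a smooth plane curve of degree $d$,
with $\mu_{\max}(G)\leq j$ for an integer $0\leq j\leq d-5$. Its
Harder--Narasimhan factors of negative slope have no sections. Applying
\ref{clifford} to the others twisted by $\cO(1)$, we get
$h^0(G)\leq r\binom{j+3}{2}$.

We may assume that $E$ is semistable. Let $C$ be the intersection of $X$ with
$n-1$ general hyperplanes. By the Grauert--M\"ulich theorem (\cite{HL},
Theorem 3.1.2), consecutive slopes of $E|_C$ differ by at most $1$ in our
normalization. So $\mu_{\max}(E|_C)\leq j:=a+r$. The restriction sequences for
the $n-1$ hyperplanes give
\begin{align*}
h^0(E)&\leq\sum_{i\geq0}\binom{i+n-2}{n-2}h^0(E(-i)|_C)\\
&\leq r\sum_{i=0}^{j}\binom{i+n-2}{n-2}\binom{j-i+3}{2}\leq r\,N(j+1).\qedhere
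\end{align*}
\end{proof}

Applying the lemma to each Harder--Narasimhan factor, we obtain:

\begin{corollary}\label{volume}
Let $d$ be large in terms of $n$. If $E$ is torsion free of rank at most $n+1$,
with slopes $a_i\in[0,3d/5]$, then
$$h^0(E)\leq N(d)\sum_i(a_i/d)^{n+1}+O(d^n).$$
\end{corollary}

\subsection{Covers of projective space}

By a {\em cover} we mean a generically finite surjective morphism $\pi:V\to\bP$
with $V$ smooth, projective and irreducible. We say that $X$ {\em lifts} to $V$
if some prime divisor of $V$ maps birationally onto $X$. We say that $X$
{\em splits} in $V$ if at least two prime divisors of $V$ dominate $X$.

\begin{proposition}\label{covers}
Let $d$ be large in terms of $n$, and let $V$ be any cover of degree $r\geq2$.
The set of $X\in U_d$ which lift to $V$ or split in $V$ has dimension at most
$$2^{-n-1}N(d)+O(d^n),$$
where the error term is independent of $V$.
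\end{proposition}

\begin{proof}
Let $D\subset V$ be a prime divisor mapping birationally onto $X$. The Hilbert
scheme of $V$ has dimension at most $h^0(\cO_D(D))$ at $D$. Pull back
$\cO_D(D)$ to a resolution of $D$, and push its divisor class forward to $X$.
We get a line bundle $M$ on $X$ with
$$h^0(\cO_D(D))\leq h^0(M),\qquad M\cdot H^{n-1}=D^2\cdot A^{n-1},$$
where $A=\pi^*\cO(1)$. The Hodge index theorem gives
$$r\,(D^2\cdot A^{n-1})=(A^{n+1})(D^2\cdot A^{n-1})\leq(D\cdot A^n)^2=d^2.$$
So $\mu(M)\leq d/2$, and \ref{volume} gives the bound for the hypersurfaces
which lift.

Suppose now that $X$ splits. Let $G$ be the Galois group of the Galois closure
of $\bC(V)/\bC(\bP)$, and let $G_X\subset G$ be a decomposition group of $X$.
The orbits of $G_X$ on the $r$ sheets correspond to the divisors of $V$
dominating $X$, so $G_X\neq G$. The fixed field of $G_X$ defines a cover of
degree at least two to which $X$ lifts. As $G$ has finitely many subgroups, we
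conclude by the first part.
\end{proof}

\subsection{Correspondences}

\begin{proposition}\label{extend}
For every $e\geq1$ there is $c=c(n,e)$ with the following property. Let $d>c$,
and let $Z\subset X\times X$ be an irreducible $n$-dimensional subvariety which
dominates both factors and has degree $e$ over the first. Then $Z$ is contained
in an irreducible subvariety $\cC\subset\bP\times\bP$ of dimension $n+1$, which
dominates both factors and has degree at most $c$ in the Segre embedding.
\end{proposition}

\begin{proof}
Let $\widetilde Z$ be a resolution of $Z$, with projections $p_1,p_2$ to $X$.
Put $H_i=p_i^*H$ and $k=d-n-2$, and let $R_i$ be the ramification divisor of
$p_i$. Then
\begin{equation}\label{hurwitz}
K_{\widetilde Z}=kH_1+R_1=kH_2+R_2.
\end{equation}
Let $C\subset X$ be a general plane section. By Bertini's theorem
$\Gamma=p_1^{-1}(C)$ is a smooth irreducible curve. We have $H_1\cdot\Gamma=ed$
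and $R_2\cdot\Gamma\geq0$, and by adjunction $R_1\cdot\Gamma$ is the degree of
the ramification of $\Gamma\to C$.

A general pencil of hyperplanes on the second factor defines a function on
$\Gamma$ of degree $\delta\leq H_2\cdot\Gamma$, which separates the points of a
general fiber of $\Gamma\to C$. So $\Gamma$ maps birationally onto a curve in
$C\times\bP^1$. This curve has self-intersection at most $2e\delta$ by the
Hodge index theorem, and adjunction gives $R_1\cdot\Gamma\leq2(e-1)\delta$.
Now (\ref{hurwitz}) yields $(k-2e+2)H_2\cdot\Gamma\leq ked$. For $k\geq4e$ we
conclude that
$$H_2\cdot\Gamma\leq2ed.$$

For $t\geq1$ let $E=p_{1*}\cO(tH_1+tH_2)$, a torsion free sheaf of rank $e$.
The bundle $E|_C$ is the direct image of a line bundle of degree at most $3ted$
on $\Gamma$. The pullback to $\Gamma$ of a semistable subbundle of $E|_C$ is
semistable, and it has a non-zero map to this line bundle. Hence
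$\mu_{\max}(E)\leq\mu_{\max}(E|_C)\leq3t$. Fix $t=t(n,e)$ such that
$$(t+1)N(t)>e\,N(3t+e+1).$$
This is possible because the two sides have degrees $n+2$ and $n+1$ in $t$. For
large $d$ the right hand side bounds $h^0(tH_1+tH_2)$, by \ref{sections}.

Let $x$ and $y$ be the coordinates on the two factors. For $1\leq i\leq n+1$,
the forms of degree $t$ in $x$ and of degree $t$ in $(y_0,y_i)$ span a space of
dimension $(t+1)N(t)$. So some such form $\Phi_i\neq0$ vanishes on $Z$. If
$d>t$, the binary form $\Phi_i(x;y_0,y_i)$ is non-zero for general $x\in X$.
Therefore, near a general point of $Z$, the locus $\Phi_1=\dots=\Phi_{n+1}=0$
is quasi-finite over the first factor. As it is defined by $n+1$ equations, it
has a component $\cC\supset Z$ of dimension $n+1$, which dominates the first
factor. By B\'ezout's theorem the degree of $\cC$ is bounded in terms of $n$
and $t$. The second projection of $\cC$ is irreducible, has bounded degree and
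contains $X$. For large $d$ it must be $\bP$.
\end{proof}

\section{Families of rational maps}

We estimate the dimension of a family of maps, first when the target is fixed
and then when the degree is fixed. The last subsection combines the two
estimates.

\subsection{Maps with fixed target}

\begin{proposition}\label{fixed}
Let $d$ be large in terms of $n$. A family of maps of any degree, with fixed
admissible target $Y$, satisfies
$$\dim B\leq\kappa_nN(d)+O(d^n).$$
\end{proposition}

\begin{proof}
We may assume that $B\to U_d$ is unramified, and that the indeterminacy locus
of $\cX\dashrightarrow Y$ has codimension at least two in each fiber. Fix
$b\in B$ and write $X=X_b$, $f=f_b$. Let $\cN$ be the reflexive sheaf of rank
$n+1$ on $X$ which, where $f$ is defined, is the normal bundle
$$(T_\bP|_X\oplus f^*T_Y)/T_X$$
of the graph of $f$ in $\bP\times Y$. There is an exact sequence
$$0\longrightarrow f^*T_Y\longrightarrow\cN\longrightarrow\cO_X(d),$$
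in which the last map is surjective in codimension one. The differential of
$\cX\dashrightarrow\bP\times Y$ defines a linear map
$\sigma:T_bB\to H^0(\cN)$. The image $\bar\sigma(v)$ of $\sigma(v)$ in
$H^0(\cO_X(d))$ is the first order deformation of $X$ in $\bP$. In particular
$\sigma$ is injective.

Let $a_0\geq\dots\geq a_n$ be the slopes of $\cN$. The map $T_\bP|_X\to\cN$ is
generically surjective, since $f$ is generically \'etale. So $a_n\geq0$.
Moreover, by \ref{vanishing},
$$\sum a_i=d-\mu(f^*K_Y)\leq d.$$
After shrinking $B$, the Harder--Narasimhan filtrations form a family
(\cite{HL}, \S2.3). We distinguish two cases.
\smallskip

(a) Suppose $a_0\leq3d/5$. By convexity $\sum(a_i/d)^{n+1}\leq\kappa_n$, and
the statement follows from \ref{volume}.
\smallskip

(b) Suppose $a_0>3d/5$. The maximal destabilizing subsheaf $\cL\subset\cN$ then
has rank one, so it is a line bundle. The slopes of $\cN/\cL$ are non-negative
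with sum less than $2d/5$. By \ref{volume}, any torsion free sheaf of rank at
most $n$ with this property has at most
$$\beta=(2/5)^{n+1}N(d)+O(d^n)$$
independent sections. If $\cL\to\cO_X(d)$ is zero, then $H^0(\cL)=0$ by
\ref{vanishing}, and $\dim B\leq\beta$. Otherwise this map identifies $\cL$
with $\cO_X(dH-D)$, where $D$ is an effective divisor, possibly zero, of slope
less than $2d/5$.

We may assume that the $D_b\subset X_b$ form a flat family of subschemes of
$\bP$. Consider the morphism $\varphi:B\to\operatorname{Hilb}(\bP)$ given by
$b\mapsto D_b$. Its differential takes values in $H^0(N_{D/\bP})$, and we have
the exact sequence
$$0\longrightarrow\cO_D(D)\longrightarrow N_{D/\bP}\longrightarrow\cO_D(d).$$
Since $D_b\subset X_b$ for all $b$, the image of $d\varphi(v)$ in
$H^0(\cO_D(d))$ is $\bar\sigma(v)|_D$. This vanishes if
$\sigma(v)\in H^0(\cL)$. Using $H^1(\cO_X)=0$, we get
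$$\operatorname{rk}d\varphi\leq h^0(\cN/\cL)+h^0(\cO_D(D))
\leq h^0(\cN/\cL)+h^0(\cO_X(D))\leq2\beta.$$
So there is a smooth irreducible $B_1\subset B$ of codimension at most $2\beta$
on which $D_b$ is constant.

Let $v$ be tangent to $B_1$. Then $\bar\sigma(v)$ vanishes on $D$, so it is the
image of a section of $\cL$. This section differs from $\sigma(v)$ by an
element of $H^0(f^*T_Y)$, which is zero by \ref{vanishing}. Hence
$\sigma(v)\in H^0(\cL)$. Since $\cL$ has rank one, it follows that the map
$$\cX|_{B_1}\dashrightarrow\bP\times Y$$
has rank at most $n+1$.

Assume $\dim B_1>0$, and let $V$ be a resolution of the closure of the image of
this map. The $X_b$ with $b\in B_1$ sweep out a dense subset of $\bP$, so
$V\to\bP$ is a cover. Its degree is at least two, because $V$ dominates $Y$ and
$Y$ is not unirational. For general $b\in B_1$ the graph of $f_b$ is a lift of
$X_b$ to $V$. By \ref{covers} we get $\dim B_1\leq2^{-n-1}N(d)+O(d^n)$.
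Therefore
$$\dim B\leq\big(2^{-n-1}+2(2/5)^{n+1}\big)N(d)+O(d^n).$$
The coefficient is less than $\kappa_n$, since $(5/6)^{n+1}+(2/3)^{n+1}<1$ for
$n\geq2$.
\end{proof}

\subsection{Maps of fixed degree}

The next estimate needs no hypothesis on the targets.

\begin{proposition}\label{bounded}
Let $m\geq2$, and let $d$ be large in terms of $n$ and $m$. Any family of maps
of degree $m$ satisfies
$$\dim B\leq\max\{1/m,2^{-n-1}\}\,N(d)+O_m(d^n).$$
\end{proposition}

\begin{proof}
Let $f:X\dashrightarrow Y$ be a member of the family. Form $X\times_YX$ over an
open subset of $Y$ above which $f$ is finite and \'etale. Let
$Z_1,\dots,Z_s\subset X\times X$ be the closures of its components other than
the diagonal. They dominate both factors, and their degrees $e_i$ over the
first satisfy $\sum e_i=m-1$. By \ref{extend} there are correspondences
$\cC_i\supset Z_i$ of bounded degree in $\bP\times\bP$. We may assume that the
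$Z_i$ and the $\cC_i$ vary algebraically over $B$. The Chow varieties which
parametrize the $\cC_i$ have dimension bounded in terms of $n$ and $m$. Passing
to a subvariety of $B$ of bounded codimension, we may therefore assume that the
$\cC_i$ are fixed.

Let $V_i\to\cC_i$ be a resolution, and let $\pi_{i1},\pi_{i2}:V_i\to\bP$ be the
two covers given by the projections. Discarding finitely many hypersurfaces, we
may assume that, over the generic point of $X$ in either factor, the resolution
is an isomorphism and the cover is \'etale. The hypersurfaces which split in
one of these covers satisfy the required bound, by \ref{covers}. We count the
remaining ones.

For such an $X$, the transform of $Z_i$ is the only divisor of $V_i$ which
dominates $X$ under $\pi_{i1}$, and the same holds for $\pi_{i2}$. Hence
$\deg\pi_{i1}=e_i$, and the $\cC_i$ are distinct from each other and from the
diagonal. So a general point $x\in\bP$, together with the points which
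correspond to it under the $\cC_i$, gives $m$ distinct points
$$y^{(1)}=x,\ y^{(2)},\dots,y^{(m)}.$$

Choose affine coordinates on $\bP$, and let $F$ be the affine equation of $X$.
Consider the rational function $u_i=F(x)/F(y)$ on $V_i$. It has order zero
along $Z_i$. Its divisor is thus supported on the preimages of the hyperplane
at infinity and on the divisors contracted by $\pi_{i1}$ or $\pi_{i2}$. This is
a finite set of divisors which does not depend on $X$. Consequently each $u_i$
belongs, up to a scalar factor, to a fixed countable set, and
$u=(u_1,\dots,u_s)$ varies in a countable union of $s$-dimensional families.

For a given $u$, the polynomial $F$ lies in the vector space
$$T(u)=\{G:\ \deg G\leq d,\ \ G(x)=u_i\,G(y)\text{ on }V_i\text{ for all }i\}.$$
Let $z$ be a general affine linear function. We claim that the map
$$T(u)^{\oplus m}\longrightarrow\{G:\deg G\leq d+m-1\},\qquad
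(G_0,\dots,G_{m-1})\longmapsto\sum G_jz^j$$
is injective. Indeed, evaluate a relation $\sum G_jz^j=0$ at $y^{(l)}$, for $x$
general, and if $l>1$ multiply by the value of the corresponding $u_i$. We get
$$\sum_jG_j(x)\,z(y^{(l)})^j=0,\qquad l=1,\dots,m.$$
The numbers $z(y^{(l)})$ are distinct, so all $G_j(x)$ vanish by Vandermonde.
This proves the claim. Hence
$$\dim T(u)\leq N(d+m-1)/m=N(d)/m+O_m(d^n),$$
and the statement follows.
\end{proof}

\subsection{Involutions}

\begin{lemma}\label{involutions}
Let $d\geq n+4$. The locus $\cR(d)$ is irreducible of codimension
$$\sum_{\substack{1\leq i\leq d\\ i\ {\rm odd}}}\binom{d-i+n}{n}-2(n+1)
=\frac{N(d)}2+O(d^n)$$
in $U_d$, and each of its members has a map of degree two to a variety of
general type. For large $d$ we have
$\dim(\Sigma(d,2)\setminus\cR(d))<\dim\cR(d)$.
\end{lemma}

\begin{proof}
There are smooth hypersurfaces whose equation is even in $x_0$: add $x_0^d$ or
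$x_0^{d-1}x_1$ to $x_1^d+\dots+x_{n+1}^d$, according to the parity of $d$. The
sum in the statement counts the monomials which are odd in $x_0$. A reflection
is given by a hyperplane and a point outside it, so reflections form an
irreducible family of dimension $2(n+1)$. Since $\operatorname{Aut}(X)$ is
finite, the first assertion follows.

Let $\Omega$ be the standard generator of $H^0(K_\bP(n+2))$. If $F$ is even in
$x_0$, the residues of the forms
$$x_0\,G(x_1,\dots,x_{n+1})\,\Omega/F,\qquad\deg G=d-n-3\geq1,$$
are invariant under $x_0\mapsto-x_0$. They descend to holomorphic forms on a
resolution of the quotient, and they define a generically finite map. So the
quotient is of general type.

Any $X\in\Sigma(d,2)$ has a birational involution. It is biregular since $K_X$
is ample. It is linear since $K_X=(d-n-2)H$ and $\operatorname{Pic}(X)$ is
torsion free. In suitable coordinates it changes the sign of $j$ variables,
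with $1\leq j\leq(n+2)/2$, and the equation of $X$ is an eigenvector. The two
eigenspaces have dimensions $(N(d)\pm\tau_j)/2$, where $\tau_j$ is the
coefficient of $t^d$ in $(1+t)^{-j}(1-t)^{j-n-2}$. We have
$$\tau_1=\frac{d^n}{2\cdot n!}+O(d^{n-1}),\qquad
\tau_j=O(d^{n-1})\quad\text{for }j\geq2.$$
The choice of coordinates contributes a bounded number of parameters. So for
large $d$ the even eigenspace for $j=1$ gives a strictly larger family than all
the others.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{uniform}
Let $n\geq2$ and $\varepsilon>0$. If $d$ is large in terms of $n$ and
$\varepsilon$, then for all $m\geq2$
$$\dim\Sigma(d,m)\leq\big(\max\{1/m,\kappa_n\}+\varepsilon\big)N(d).$$
\end{theorem}

\begin{proof}
Let $c$ be the constant of \ref{moduli}, and fix
$m_0\geq2c\,(n+1)!/\varepsilon$. Consider a family of maps of degree $m$ over
$B$ with admissible targets. If $m>m_0$ then
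$c\,d^{n+1}/m\leq\varepsilon N(d)/2$, so \ref{moduli} and \ref{fixed} give
$$\dim B\leq(\kappa_n+\varepsilon/2)N(d)+O(d^n),$$
with an error term independent of $m$. For the finitely many values $m\leq m_0$
we apply \ref{bounded}, noting that $2^{-n-1}<\kappa_n$.
\end{proof}

\begin{theorem}\label{main}
For every $n\geq2$ there is $d_0(n)$ such that for $d\geq d_0(n)$
$$\operatorname{codim}_{U_d}\Sigma(d)=\operatorname{codim}_{U_d}\cR(d)=
\sum_{\substack{1\leq i\leq d\\ i\ {\rm odd}}}\binom{d-i+n}{n}-2(n+1),$$
and $\dim(\Sigma(d)\setminus\cR(d))<\dim\cR(d)$.
\end{theorem}

\begin{proof}
Take $\varepsilon=1/12$ in \ref{uniform}. Since $\kappa_n<1/3$, for large $d$
and all $m\geq3$ we have
$$\dim\Sigma(d,m)\leq\tfrac5{12}N(d)<\dim\cR(d).$$
The case $m=2$ and the value of the codimension are given by
\ref{involutions}.
\end{proof}

\begin{corollary}
Let $d\geq d_0(n)$, and let $T\subset U_d$ be an irreducible closed subvariety
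with $\dim T\geq\dim\cR(d)$, different from the closure of $\cR(d)$. Then the
very general $X\in T$ has $s(X)=1$. If $n=2$, every field $K$ with
$\bC\subset K\subsetneq\bC(X)$ is purely transcendental over $\bC$.
\end{corollary}

\begin{proof}
By \ref{main} the very general $X\in T$ is not in $\Sigma(d)$. For $n=2$ the
subfields of transcendence degree one are also rational, since $q(X)=0$.
\end{proof}

\begin{remark}\em
The term $1/m$ in \ref{uniform} cannot be lowered. If $m$ divides $d$, the
smooth hypersurfaces $F(x_0^m,x_1,\dots,x_{n+1})=0$ form a family of dimension
$N(d)/m+O_m(d^n)$, and for large $d$ their cyclic quotients are of general
type. In particular $1/3$ is the best constant once involutions are excluded.

We do not claim that $\kappa_n$ is optimal, but it cannot be replaced by zero.
Pull back a fixed smooth hypersurface of degree $n+3$ by the general
endomorphisms of $\bP$ given by forms of degree $a$. Then $d=a(n+3)$ and
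$m=a^{n+1}$, and by the finiteness theorem of \cite{KO} the resulting family
has dimension $(n+2)N(a)-1$. This is asymptotic to $(n+2)(n+3)^{-n-1}N(d)$.
\end{remark}

\end{document}
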